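# Infinitely many spineless smoothings of a knot trace, with applications to aspherical and nonorientable 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayden and Piccirillo found homeomorphic pairs of 4-manifolds in which one member is the $n$-trace of a slice knot and the other is not a knot trace. We show that, for every $n$, the $n$-trace of a single slice knot has infinitely many smoothings that are not knot traces. Their interiors are pairwise non-diffeomorphic, and all their nonzero second homology classes have large PL genus. We deduce that there is a closed, aspherical, nonorientable 4-manifold with infinitely many smooth structures.

## 1. Introduction

Manifolds and embeddings are smooth unless called PL. PL embeddings need not be locally flat. The $n$-trace $X_n(K)$ is $B^4$ with an $n$-framed 2-handle attached along $K$. A *spine* is an embedded closed surface whose inclusion is a homotopy equivalence.

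### Previous results

Hayden and Piccirillo [HP, Theorem 1.1] proved that for every $n$ there are infinitely many homeomorphic *pairs* $W,W'$ such that $W'$ is the $n$-trace of a slice knot and $W$ is not a knot trace. Their $W$ has no PL spine, and their Theorem 4.1 gives analogous pairs homotopy equivalent to surfaces of any genus. Other PL-spineless examples appear in [LL, LLP] and were announced in [Y1]. Unbounded PL genus in homology balls is proved in [HSZ].

Infinite exotic families of small compact 4-manifolds are also known. Gompf [G], using [AR], found contractible ones. Yasui [Y2] showed that every 2-handlebody can be modified to have infinitely many smooth structures. His modification preserves the homotopy type and intersection form, but preserves the boundary only up to homology cobordism. Nakamura [N] obtained infinite families with intersection form $\langle0\rangle$ by torus surgery on knot traces.

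Davis, Hayden, Huang, Ruberman and Sunukjian [DHHRS] used the pairs of [HP] to construct exotic closed aspherical 4-manifolds. Baykur [B] obtained arbitrarily large *finite* numbers of smooth structures on closed nonorientable aspherical 4-manifolds. He records as open whether any closed nonorientable 4-manifold has infinitely many [B, Question 7].

### New results

Let $\#_n\mathbb{CP}^2$ mean $S^4$ for $n=0$ and $\#_{|n|}\overline{\mathbb{CP}}{}^2$ for $n<0$.

**Theorem A.** *Let $n\in\mathbb Z$, $g\ge0$ and $N\ge1$. There are compact oriented 4-manifolds $V_0,V_1,V_2,\dots$, each homotopy equivalent to the closed orientable surface of genus $g$ and with intersection form $\langle n\rangle$, such that:*

1. *The $V_k$ have the same boundary and are homeomorphic rel boundary. The manifold $V_0$ has a smooth spine. If $g=0$, then $V_0=X_n(K)$ for a slice knot $K$.*
2. *Every $V_k$ embeds in $\#_n\mathbb{CP}^2$.*
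3. *If $k\ge1$ and $m\ne0$, every closed oriented PL surface in $V_k$ representing $m$ times a generator of $H_2(V_k)$ has genus greater than $N|m|$.*
4. *If there is an embedding $V_l\to V_k$, of either orientation, that is nonzero on $H_2$, then $l$ divides $k$.*

By (4), the interiors of the $V_k$ are pairwise non-diffeomorphic. In a 4-manifold without 1-handles, every second homology class is represented by a PL sphere [HP, §2]. So the case $g=0$ strengthens the main theorem of [HP] as follows.

**Corollary.** *For every $n$ there is a slice knot $K$ such that $X_n(K)$ has infinitely many smoothings with pairwise non-diffeomorphic interiors, none of which contains a homologically essential PL sphere. None is a knot trace or has a handle decomposition without 1-handles.*

Because (4) obstructs embeddings, and not only diffeomorphisms, it has consequences for closed manifolds.

**Theorem B.**

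*(a) There is a closed, aspherical, nonorientable 4-manifold with infinitely many pairwise non-diffeomorphic smooth structures. They remain pairwise non-diffeomorphic on the orientation double cover.*

*(b) There are homeomorphic closed orientable 4-manifolds $Q_0,Q_1,\dots$ with pairwise non-diffeomorphic universal covers, such that $Q_0$ contains a smooth 2-sphere of infinite order in $H_2$, while for $k\ge1$ every PL embedded 2-sphere in $Q_k$ is null-homotopic.*

Part (a) answers the existence question recorded in [B]. To my knowledge it also gives the first closed aspherical 4-manifolds, orientable or not, with infinitely many smooth structures. We do not address the question in [HP] about topological spines.

### Method

The $V_k$ are obtained from $V_0$ by $1/k$ surgery on one null-homologous torus. The smooth spine of $V_0$ forces certain Seiberg–Witten invariants of a closed manifold containing $V_l$ to be divisible by $l$. We embed $V_k$ in a closed manifold where such an invariant equals $\pm k$.

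The construction uses Gompf's infinite order cork [G] and Szabó's manifolds [S], as described in [FS2]. The doubling argument for (3) comes from [HP] and [Y1]. Section 6 follows the strategy of [DHHRS]. The new ingredients are the 2-handle of §3.2, the embedding of §4, and the divisibility obstruction (4).

## 2. Quoted results

For a closed simply connected oriented $X$ with $b^+>1$, we view $SW_X$ as an integer-valued function on characteristic elements of $H_2(X)$. A class $c$ is *basic* if $SW_X(c)\ne0$. Overall signs will not matter.

**(F1)** [F] Every homeomorphism between the boundaries of two compact contractible 4-manifolds extends to a homeomorphism of the manifolds.

**(F2) Adjunction** [KM, MST, FS1]. Let $c$ be basic, and let $F\subset X$ be a closed connected oriented surface with $[F]\neq0$ and $F\cdot F\ge0$. Then $2g(F)-2\ge F\cdot F+|c\cdot F|$.

**(F3) Blow-up** [FS1]. If $e$ is the exceptional class, then $|SW_{X\#\overline{\mathbb{CP}}{}^2}(c\pm e)|=|SW_X(c)|$.

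**(F4) Torus surgery** ([MMS]; see [FS2, §2]). Let $\lambda$ be a framed knot in a 3-manifold $H$, and let $H\times S^1\subset Y$, where $Y$ is closed and simply connected with $b^+\ge3$. Suppose that $T=\lambda\times S^1$ is null-homologous in $Y$ and that the framing push-off of $\lambda$ is null-homologous in $Y\setminus T$. Form $Y_l$ by performing $1/l$ Dehn surgery on $\lambda$, times $S^1$. Under the natural identification of second homology,
$$SW_{Y_l}(c)\equiv\pm SW_Y(c)\pmod l .$$

**(F5)** Let $R$ be the exterior of a regular fiber in the rational elliptic surface $E(1)$. Every orientation-preserving diffeomorphism of $\partial R=T^3$ extends over $R$ ([M]; [GS, §8.3]). So the oriented gluing of $R$ to a $T^3$ boundary component does not depend on the gluing map.

The manifold $R$ contains two disjoint 2-handles attached to the fiber neighborhood $S^1\times S^1\times D^2$. Their attaching circles are the two coordinate circles, placed in distinct boundary fibers. Their framings are $-1$ relative to the translation-invariant framing of $T^3$. These are the usual vanishing cycles [GS, §8.2].

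**(F6) Link surgery** [FS2, §1]. Let $M$ be the exterior of a two-component link $L\subset S^3$ with linking number zero. Gluing two copies of $R$ to $M\times S^1$ gives a simply connected manifold $E(1)_L$ with $b^+=3$. The tori $T_i=(\text{meridian})\times S^1$ are linearly independent in homology. The Seiberg–Witten polynomial is the Alexander polynomial $\Delta_L(t_1,t_2)$, with $t_i=\exp(2T_i)$.

Performing $1/k$ surgery on one component of the Borromean rings turns the other two into a $k$-twisted Whitehead link. Its polynomial is $\pm k(t_1^{1/2}-t_1^{-1/2})(t_2^{1/2}-t_2^{-1/2})$. For this link, therefore, $|SW(\pm T_1\pm T_2)|=|k|$.

## 3. The construction

Reversing orientations changes the sign of $n$ and mirrors $K$, so we assume $n\ge0$. Fix an integer
$$j\ge\max(n+3,\;4N,\;2g).$$

### 3.1. A thickened knot exterior

Let $P$ be a torus with an open disk removed. Choose simple closed curves $x,y\subset P$ meeting transversely once. Choose disjoint properly embedded arcs $a,b$ such that $a$ meets $x$ once and misses $y$, while $b$ meets $y$ once and misses $x$. Thus $P$ is a square with two bands whose cocores are $a$ and $b$, and the endpoints of $a$ and $b$ alternate around $\partial P$.

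Put $I=[-1,1]$ and
$$H=P\times I,\qquad D_a=a\times I,\qquad D_b=b\times I,\qquad x^+=x\times\{1\},\qquad y^-=y\times\{-1\}.$$
Identify $P$ with $P\times\{0\}$, and fix the following data.

- A curve $\lambda\subset\operatorname{int}P$ parallel to $\partial P$ and disjoint from $x\cup y$, framed by $P$.
- An endpoint $q$ of $a$.
- An arc $\delta\subset\partial P$ that starts at $q$, passes the next endpoint of $b$, and stops just beyond it at a point $p$.
- Distinct points $z_0,z_1,z_2\in S^1$, and an orientation of $H\times S^1=(P\times S^1)\times I$.

Attach 2-handles $h_x,h_y$ to $H\times S^1$ along $x^+\times\{z_1\}$ and $y^-\times\{z_2\}$, with framing $-1$ relative to $\partial H$. As in [G, §2], extend their cores by the annuli $(x\times I)\times\{z_1\}$ and $(y\times I)\times\{z_2\}$, and delete tubular neighborhoods of the two resulting disks. What remains is a product
$$B=E\times I\ \subset\ (H\times S^1)\cup h_x\cup h_y .$$
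Here $E$ is obtained from $P\times S^1$ by surgery on $x\times\{z_1\}$ and $y\times\{z_2\}$, with coefficients $\pm1$ of opposite signs relative to the pages. Away from the two annuli, the product structure on $B$ is that of $(P\times S^1)\times I$.

The surgeries insert Dehn twists about $x$ and $y$ into the monodromy. Hence $E$ is the exterior of the figure-eight knot $\kappa$, and the circles $\{\mathrm{pt}\}\times S^1\subset\partial E$ are meridians. The page $P\times\{z_0\}$ is a plumbing of two Hopf bands with cores $x$ and $y$.

Write $a_0=a\times\{z_0\}$ and $b_0=b\times\{z_0\}$. Let $G$ be $E$ with a thin open neighborhood $\nu(b_0)$ removed.

**Lemma 1.** *The manifold $G$ is a genus two handlebody. It is cut into a ball by disjoint disks $\Delta_p,\Delta_q$ that miss $a_0$. The disk $\Delta_p$ meets $\{p\}\times S^1$ once and misses $\{q\}\times S^1$, and the reverse holds for $\Delta_q$.*

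*Proof.* The plumbing sphere contains the common square of the two Hopf bands. It splits $S^3$ into an upper ball containing the band with cocore $a_0$, and a lower ball containing the band with cocore $b_0$. Each band has unknotted core. So each pair (ball, band) is homeomorphic to $(D^2\times I,\,d\times I)$, where $d$ is an arc in $\operatorname{int}D^2$. The knot $\kappa$ consists of the four edges of these bands.

Removing from the lower ball a neighborhood of its two edges and of $b_0$ leaves a collar on a four-holed sphere. So $G$ is the exterior of the two upper edges in the upper ball, together with this collar.

In the upper ball, join the endpoints of $d$ to $\partial D^2$ by disjoint arcs that otherwise miss $d$, and multiply these arcs by $I$. The resulting disks, extended across the collar, cut $G$ into a ball and miss $a_0$. They are dual to the meridians of the two components of $\kappa\setminus\partial b_0$. The points $p$ and $q$ lie in different components, because $\delta$ crosses $\partial b$ once. ∎

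### 3.2. Two more handles

Choose a short interval $Z\subset S^1$ around $z_0$, away from the surgery regions, such that $a\times Z$ misses $\Delta_p\cup\Delta_q\cup\nu(b_0)$. Define two disjoint framed knots, which lie in both $\partial H\times S^1$ and $\partial B$.

- The knot $\mu=\{p\}\times S^1$ has the product framing.
- The knot $J=\{(J_z,z):z\in S^1\}$ lies on the torus $\partial D_a\times S^1$ and is framed by this torus. Here $J_z=q$ for $z\notin Z$, and $J_z$ travels $j$ times around $\partial D_a$ as $z$ crosses $Z$.

The next lemma fixes the direction of travel.

**Lemma 2.** *There is a properly embedded annulus $A\subset B$ with boundary $\mu\cup J$ that meets the disk $b_0\times I$ transversely in one point. For one direction of travel, its normal Euler number relative to the given framings is $+j$.*

*Proof.* We take $A=\bigcup_z\delta_z\times\{z\}$, where $\delta_z$ is a smooth family of properly embedded arcs in $H$ from $p$ to $J_z$. Any such union is embedded.

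For $z\notin Z$, let $\delta_z$ be $\delta$ with its interior pushed slightly into $H$. As $z$ crosses $Z$, move the arc in three stages.

1. Keeping the endpoints fixed, drag the part next to $q$ along a radius of $D_a$. The arc now arrives perpendicularly at the center of $D_a$, bends, and follows that radius to $q$.
2. Rotate the radius $j$ times around $D_a$.
3. Reverse stage 1.

Every $\delta_z$ crosses $D_b$ once, so $A$ meets $b_0\times I=D_b\times\{z_0\}$ once. Near $z_1$ and $z_2$ the arcs stay close to $\partial P\times I$, so $A\subset B$.

The normal bundle of $A$ consists of the normal planes of the arcs in $H$. The constant part of the family contributes nothing to the Euler number, and stages 1 and 3 cancel.

In stage 2, extend the framing of $J$ along the radius as the normal vector to $D_a$, and continue it around the bend. On the fixed perpendicular segment it becomes a vector parallel to the rotating radius, so it makes $j$ full turns. The Euler number is therefore $\pm j$, and reversing the direction of travel reverses its sign. ∎

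Choose the direction that gives $+j$. Attach a 2-handle $h_\mu$ along $\mu$ with framing $-2$, and a 2-handle $h_J$ along $J$ with framing $n+2-j$. Put
$$C=B\cup h_\mu,\qquad W=C\cup h_J .$$
The knot $J$ bounds the disk $D=A\cup\operatorname{core}(h_\mu)$ in $C$. The sphere $S=D\cup\operatorname{core}(h_J)$ satisfies
$$S\cdot S=j-2+(n+2-j)=n .$$

**Lemma 3.** *$W\cong X_n(K)$ for a slice knot $K$.*

*Proof.* The manifold $G\times I$ consists of a 0-handle and two 1-handles, with cocores $\Delta_p\times I$ and $\Delta_q\times I$. The manifold $B$ is obtained from it by attaching one 2-handle, whose cocore is $b_0\times I$.

The spiral part of $J$ lies in $(a\times Z)\times I$, so it misses the cocores of both 1-handles. By Lemma 1, $\mu$ passes once over the first 1-handle and misses the second, while $J$ passes once over the second and misses the first. Hence $(G\times I)\cup h_\mu\cup h_J\cong B^4$.

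Thus $W$ is a 4-ball with a single 2-handle attached along some knot $K$. By Lemma 2, $S$ meets the cocore of this handle transversely once. Taking the handle thin, we may assume that $S$ meets it in a core disk. The rest of $S$ is then a slice disk for $K$, and the framing is $S\cdot S=n$. ∎

### 3.3. The surgeries

The torus $T=\lambda\times S^1$ lies in the interior of $B$. For $k\ge0$, let $B_k\subset C_k\subset W_k$ be the results of $1/k$ surgery on $\lambda$, times $S^1$. The boundaries are unchanged, and $k=0$ gives back $B\subset C\subset W$.

**Lemma 4.** *Each $C_k$ is contractible, and each $W_k$ embeds in $\#_n\mathbb{CP}^2$ preserving orientation.*

*Proof.* The manifold $C$ is homotopy equivalent to a knot exterior with a meridian disk attached, so it is contractible.

The annulus $\lambda\times[0,1]\subset H$ joins $\lambda$ to $\partial H$ and induces its framing. Twisting along it identifies the surgered $H$ with $H$, by a diffeomorphism that is the identity away from the annulus. Multiplying by $S^1$ gives a diffeomorphism $B_k\cong B$ that is the identity near $\mu$, though not on the whole boundary. Hence $C_k\cong C$ is contractible.

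The closed manifold $C_k\cup_\partial-C_0$ is obtained from $B_k\cup_\partial-B_0$ by surgery on the circle $\mu$. Since $\pi_1SO(3)=\mathbb Z/2$, it depends only on the parity of the framing of $h_\mu$ (compare [G, §2]). So we may replace the framing $-2$ by $0$. With framing $0$, both halves are diffeomorphic to
$$(E\cup\text{a 3-dimensional 2-handle along a meridian})\times I=B^3\times I .$$
By Cerf's theorem, $C_k\cup_\partial-C_0\cong S^4$.

A neighborhood of $D\subset-C_0$ is a 2-handle attached to $C_k$ along $J$. Since $S\cdot S=n$, its framing is $n$ less than that of $h_J$. Summing $D$ with $n$ copies of $(\mathbb{CP}^2,\mathbb{CP}^1)$ corrects the framing and embeds $W_k$. ∎

In particular $H_2(W_k)\cong\mathbb Z$. Let $\alpha$ be a generator. It runs algebraically once over $h_J$. By (F1), the identity of $\partial C$ extends to a homeomorphism $C_0\to C_k$. So $W_k$ is homeomorphic to $W_0$ rel boundary, and $\alpha\cdot\alpha=n$.

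## 4. A closed manifold containing $W_k$

**Proposition 5.** *For $k\ge1$, the manifold $W_k$ embeds, preserving orientation, in a closed simply connected 4-manifold $\mathcal X_k$ with $b^+=3$ that has a class $c$ satisfying*
$$|SW_{\mathcal X_k}(c)|=k,\qquad c\cdot\alpha\ge j .$$

*Proof.* **The link.** Embed $P$ in $S^3$ as a punctured Heegaard torus, so that $x^+$ and $y^-$ bound disjoint disks in the handlebody $H'$ complementary to $H$. Let $L_1,L_2$ be the curves $\partial D_a,\partial D_b$ pushed into $H'$. They are small circles around the two bands of the standard genus one Seifert surface of the unknot $\lambda$. So $L_1\cup L_2\cup\lambda$ is the Borromean rings.

Let $P_1,P_2\subset\partial H$ be disjoint regular neighborhoods of $x^+\cup\partial D_a$ and $y^-\cup\partial D_b$, with $p\in\operatorname{int}P_2$. Each is a punctured torus. The curve $\partial P_1$ is a band sum of two copies of $x^+$, so it bounds a disk in $H'$. This disk cuts $H'$ into two solid tori with cores $L_1,L_2$ and meridians $x^+,y^-$.

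The exterior $M$ of $L=L_1\cup L_2$ is therefore $H$ with one 3-dimensional 2-handle attached. Its boundary tori $\partial_iM$ are the $P_i$ capped off by disks.

**The handles.** Consider the two boundary 3-tori of $M\times S^1$.

The torus $\partial_1M\times S^1$ contains $x^+\times\{z_1\}$ and $J$. Use $x^+$, $\partial D_a$ and $S^1$ as coordinate circles. The knot $J$ lies on the coordinate torus $\partial D_a\times S^1$, which $x^+\times\{z_1\}$ pierces once. A nonseparating simple closed curve on a once-punctured torus is determined up to isotopy by its homology class. So we can straighten $J$ to a linear circle without moving the piercing point.

The torus $\partial_2M\times S^1$ contains $y^-\times\{z_2\}$ and $\mu$, which are already linear in the analogous coordinates.

In each 3-torus we now have two disjoint linear circles whose homology classes extend to a basis. Their reference framings are translation-invariant. An orientation-preserving diffeomorphism therefore carries them, with these framings, to the two vanishing cycles in (F5). Use these diffeomorphisms to glue in two copies of $R$. By (F5) the result is $E(1)_L$. It contains $H\times S^1$ together with four disjoint $(-1)$-framed 2-handles, attached along
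$$x^+\times\{z_1\},\qquad y^-\times\{z_2\},\qquad \mu,\qquad J .$$

Blow up once on the core of the third handle, and $j-n-3$ times on the core of the fourth. The proper transforms have framings $-2$ and $n+2-j$. The blown-up manifold thus contains $(H\times S^1)\cup h_x\cup h_y\cup h_\mu\cup h_J$, and hence $W$.

**The invariant.** Now perform the surgery on $T$. It changes $W$ to $W_k$, and $M$ to the exterior of a $k$-twisted Whitehead link. Let $\mathcal X_k$ be the resulting closed manifold, with exceptional classes $e_i$. By (F5), (F6) and (F3), every class
$$c=\pm T_1\pm T_2+\textstyle\sum_i\pm e_i$$
has $|SW_{\mathcal X_k}(c)|=k$.

Push $T_1=x^+\times S^1$ slightly into the first copy of $R$. There it can meet only the handles $h_x$ and $h_J$. In $\partial_1M\times S^1$, its intersection numbers with their attaching circles are $0$ and $\pm j$. Since $\alpha$ runs algebraically once over $h_J$, we get $T_1\cdot\alpha=\pm j$. Choose the signs in $c$ so that every term pairs nonnegatively with $\alpha$. Then $c\cdot\alpha\ge j$. ∎

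In particular, $\alpha$ has infinite order in $H_2(\mathcal X_k)$.

## 5. Proof of Theorem A

Add $g$ local unknotted tubes to the core of $h_J$, obtaining a surface $F_g\subset h_J$ with boundary $J$. Define
$$V_k=C_k\cup(\text{a tubular neighborhood of }F_g)\subset W_k .$$
For $g=0$ this is a copy of $W_k$. Since $C_k$ is contractible, $V_k$ is homotopy equivalent to the closed surface $F_g/\partial F_g$. The inclusion $V_k\subset W_k$ is an isomorphism on $H_2$, so the intersection form is $\langle n\rangle$. We again call the generator $\alpha$.

**(1) and (2).** The homeomorphisms $C_0\to C_k$ extend by the identity to homeomorphisms $V_0\to V_k$ rel boundary. The surface $D\cup F_g$ is a smooth spine of $V_0$. The remaining claims follow from Lemmas 3 and 4.

**(3).** Let $F\subset\operatorname{int}V_k$ be a PL surface of total genus $h$ representing $m\alpha$. After tubing its components together, we may assume that it is connected. We may also assume that it is smooth away from finitely many cone points.

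Let $O$ be a small 4-ball neighborhood of an arc in $F$ through all the cone points. Then $F^\circ=F\setminus\operatorname{int}O$ is a smooth surface of genus $h$ with one boundary component.

The manifold $V_k$ lies in both $\mathcal X_k$ and $\#_n\mathbb{CP}^2$. Remove the interior of $O$ from each, reverse the orientation of the second, and glue by the identity of $\partial O$. The result is $\mathcal X_k\#_n\overline{\mathbb{CP}}{}^2$. The two copies of $F^\circ$ form a smooth closed surface $\widehat F$ of genus $2h$, with
$$\widehat F\cdot\widehat F=m^2n-m^2n=0 .$$
The component of $[\widehat F]$ in $H_2(\mathcal X_k)$ is $m\alpha$. By (F3), with suitable signs on the new exceptional classes, some basic class pairs with $\widehat F$ to give absolute value at least $|m|j$. Now (F2) gives
$$4h-2\ge|m|j\ge4N|m| .$$
Hence $h>N|m|$.

**(4).** Every integer divides $0$, so assume $k\ge1$. Let $\iota:V_l\to V_k\subset\mathcal X_k$ be an embedding with $\iota_*\alpha=m\alpha$ and $m\neq0$.

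Form $Y$ from $\mathcal X_k$ by replacing $\iota(C_l)$ with $C_0$. By (F1), $Y$ is homeomorphic to $\mathcal X_k$. Identify their second homology groups through the common complement of the contractible piece, and let $c$ be the class from Proposition 5.

The manifold $Y$ contains a copy of $V_0$. Its spine is a smooth surface of genus $g$ in the class $m\alpha$. Whichever orientation $\iota$ has, this surface has square $m^2n\ge0$ in $Y$. Since
$$|c\cdot m\alpha|\ge j>2g-2,$$
(F2) gives $SW_Y(c)=0$.

If $l=0$, then $Y=\mathcal X_k$, which contradicts $|SW_{\mathcal X_k}(c)|=k$. So $l\ge1$, and $\mathcal X_k$ is obtained from $Y$ by $\pm1/l$ surgery on $T$.

The torus $T$ is null-homologous because it lies in the contractible manifold $C_0$. The framing push-off of $\lambda$ bounds a subsurface of the page $P\times\{z_0\}$ disjoint from $T$. So (F4) applies and gives
$$\pm k=SW_{\mathcal X_k}(c)\equiv\pm SW_Y(c)=0\pmod l .\qquad∎$$

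## 6. Proof of Theorem B

### The reflection construction

Take the manifolds $V_k$ of Theorem A with $n=0$, $N=1$ and $g\in\{0,1\}$. Their common boundary has a flag triangulation in which every 4-cycle has a diagonal [PS]. Let $\Gamma$ be the associated right-angled Coxeter group. It has one generating involution for each vertex, and two generators commute when they span an edge.

Define $U_k=(\Gamma\times V_k)/\!\sim$, where $(\gamma,v)\sim(\gamma s,v)$ whenever $v$ lies in the 3-cell of $\partial V_k$ dual to the vertex $s$. The copies of $V_k$ in $U_k$ are called *chambers*. We use the following standard facts ([D1, D2]; see [DHHRS] for the smooth 4-dimensional setting).

- $U_k$ is a smooth orientable 4-manifold without boundary. The group $\Gamma$ acts smoothly, properly and cocompactly, and permutes the chambers freely. Each generator reverses orientation.
- The chambers can be ordered so that the union $U_k^r$ of the first $r$ chambers is their boundary connected sum. Every compact subset of $U_k$ lies in some $U_k^r$.
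- Every torsion element of $\Gamma$ is conjugate to a product of distinct generators spanning a simplex.
- Because every 4-cycle has a diagonal, $\Gamma$ is word hyperbolic. In particular it contains no $\mathbb Z^2$.

By Theorem A(1), the $U_k$ are $\Gamma$-equivariantly homeomorphic.

Let $\Gamma^+$ be the kernel of the abelianization map $\Gamma\to(\mathbb Z/2)^{\text{vertices}}$. Choose a vector $w$ with exactly five nonzero coordinates, and let $\Gamma^-$ be the preimage of $\{0,w\}$. A nontrivial torsion element maps to a vector with between one and four nonzero coordinates. So both subgroups are torsion-free, and they act freely on $U_k$.

Therefore $Q_k^\pm=U_k/\Gamma^\pm$ are closed smooth 4-manifolds whose homeomorphism types do not depend on $k$. Elements mapping to $w$ reverse orientation. Hence $Q_k^-$ is nonorientable, and $Q_k^+$ is its orientation double cover.

**Lemma 6.** *For every nonzero $\beta\in H_2(U_k^r)$, there is an embedding $U_k^r\to V_k$ that is nonzero on $\beta$. Consequently, if $U_l$ is diffeomorphic to $U_k$, then $l=k$.*

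*Proof.* The group $H_2(U_k^r)$ is the direct sum of the second homology groups of its chambers. Choose a chamber in which $\beta$ has nonzero component, and write $U_k^r\cong V_k\natural V'$ accordingly.

Here $V'$ is a boundary sum of copies of $\pm V_k$, so it embeds in a 4-ball by Theorem A(2). This gives an embedding $V_k\natural V'\to V_k\natural B^4\cong V_k$. On $H_2$ it is the projection to the chosen summand, which proves the first claim.

A diffeomorphism $U_l\to U_k$ embeds a chamber $V_l$ in some $U_k^r$, nontrivially on $H_2$. The first claim and Theorem A(4) give $l\mid k$. By symmetry $k\mid l$. ∎

### Proof of (b)

Take $g=0$ and $Q_k=Q_k^+$. Then $U_k$ is simply connected, so it is the universal cover of $Q_k$. These covers are pairwise non-diffeomorphic by Lemma 6.

The spine of $V_0$ embeds in $Q_0$. It has infinite order in homology, because the folding map $Q_0\to U_0/\Gamma=V_0$ sends it to $\alpha$.

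Let $k\ge1$, and suppose that a PL embedded sphere in $Q_k$ is not null-homotopic. It lifts to a PL embedded sphere in $U_k$, which is nonzero in homology by the Hurewicz theorem. Lemma 6 then gives a homologically essential PL sphere in $V_k$. This contradicts Theorem A(3). ∎

### Proof of (a)

Take $g=1$. Each $U_k^r$ is homotopy equivalent to a wedge of tori, so $U_k$ and $Q_k^\pm$ are aspherical. The group $\pi_1U_k$ is a free product of copies of $\mathbb Z^2$, one for each chamber.

Fix a sign, and let $\phi:Q_l^\pm\to Q_k^\pm$ be a diffeomorphism. By Lemma 6, it suffices to show that $\phi$ lifts to a diffeomorphism $U_l\to U_k$. Consider the exact sequence
$$1\to\pi_1U_k\to\pi_1Q_k^\pm\to\Gamma^\pm\to1 .$$
Let $\Lambda\cong\mathbb Z^2$ be the image under $\phi_*$ of a chamber subgroup of $\pi_1U_l$. We claim that $\Lambda\subset\pi_1U_k$.

Since $\Gamma$ contains no $\mathbb Z^2$, there is a nontrivial $u\in\Lambda\cap\pi_1U_k$. Represent it by a loop $\ell$ in some $U_k^r$. Suppose that some $t\in\Lambda$ has nontrivial image $\tau\in\Gamma^\pm$. Because $t$ commutes with $u$, the loop $\ell$ is freely homotopic in $U_k$ to $\tau^i\ell$ for every $i$.

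The element $\tau$ has infinite order, so we can choose $i$ such that $\tau^iU_k^r$ and $U_k^r$ have no chamber in common. Consider the retraction $\pi_1U_k\to\pi_1U_k^r$ that kills the groups of all chambers not in $U_k^r$. It kills the conjugacy class of $\tau^i\ell$, because $\pi_1(\tau^iU_k^r)$ is generated by conjugates of such chamber groups. But it does not kill $\ell$. This contradiction proves the claim.

The chamber subgroups generate $\pi_1U_l$, so $\phi_*(\pi_1U_l)\subset\pi_1U_k$. The same argument applied to $\phi^{-1}$ gives equality. Thus $\phi$ lifts to a diffeomorphism $U_l\to U_k$, and $l=k$.

So the $Q_k^-$ are homeomorphic, pairwise non-diffeomorphic, closed aspherical nonorientable 4-manifolds. Their orientation double covers $Q_k^+$ are also pairwise non-diffeomorphic. ∎
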